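# Checkable certificates for compact topological manifolds and their homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freedman and Zuddas proved that a compact topological 4-manifold is determined by a finite certificate. We prove an algorithmic strengthening in every dimension. There is a decidable set of certificates representing all compact topological $n$-manifolds. An atlas can be computed from a certificate, and a certificate can be extracted from finitely much information about any atlas. The set of pairs of certificates of homeomorphic manifolds is recursively enumerable. Every compact topological manifold has a computable structure, unique up to computable homeomorphism, and for $n\ge4$ the homeomorphism problem is exactly as hard as the halting problem.

## 1. Introduction

Manifolds are metrizable and second countable. They may have boundary and need not be connected or orientable. We write r.e. for recursively enumerable. A condition is *semidecidable* if some algorithm halts exactly when it holds.

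### Previous results

Cheeger and Kister [CK] proved that there are only countably many compact topological manifolds. Their argument does not list them. Bergfalk and Smythe [BS] use it to classify compact manifolds in the Borel sense, which does not give algorithms.

Freedman and Zuddas [FZ] proved that every compact topological 4-manifold $M$ is provably specified by finite data. The data consist of a triangulated part of the punctured manifold and a finite part of a proper $h$-cobordism, which together guarantee a flat 3-sphere around the puncture. They do not give algorithms for recognizing valid data, finding the data from $M$, computing charts from the data, or comparing two sets of data.

Bastl et al. [B+] represent closed, oriented, simply connected topological 4-manifolds by framed links, and decide homeomorphism in that class.

For general fundamental groups, homeomorphism of triangulated $n$-manifolds is undecidable when $n\ge4$, by Markov [Ma]. PL homeomorphism is semidecidable by a search through stellar moves, but that search misses homeomorphisms between different PL structures. In their 2026 account, Friedl, Hirsch and Kegel [FHK, §1] note that the homeomorphism problem is RE-hard and leave its RE-completeness undetermined. They also remark that they know no good way to present general topological manifolds as input to algorithms.

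### New results

Roughly, a *computable manifold* is a manifold with a finite atlas whose transition maps can be evaluated to any precision by a program. The definition is in §4; see [AC] for a related one. Fix $n\ge1$.

**Theorem A.** *There is a decidable set $\mathcal C_n$ of finite strings, called certificates, and a compact topological $n$-manifold $M_c$ for each $c\in\mathcal C_n$, with the following properties.*

1. **Completeness.** *Every compact topological $n$-manifold is homeomorphic to some $M_c$.*
2. **Reconstruction.** *An algorithm produces $M_c$, as a computable manifold, from $c$.*
3. **Extraction.** *Given oracle access to any finite atlas of a compact $n$-manifold $M$, computable or not, an algorithm halts after finitely many queries and outputs $c$ with $M_c\cong M$. The same can be done from a PL triangulation of $M$.*
4. **Comparison.** *Given $c,c'\in\mathcal C_n$, an algorithm halts if and only if $M_c\cong M_{c'}$. When it halts, it outputs a program for a homeomorphism.*

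Parts 1 and 2 with $n=4$ contain the theorem of [FZ]. Parts 3 and 4 come from the following result.

**Theorem B.** *Given compact computable $n$-manifolds $X$ and $Y$, an algorithm enumerates a set of computable homeomorphisms $X\to Y$ that is uniformly dense in the set of all homeomorphisms $X\to Y$.*

Thus every compact topological manifold has a computable structure, unique up to computable homeomorphism. For Lipschitz and quasiconformal structures, both existence and uniqueness fail in dimension 4 [DS].

**Corollary C.** *For each $n\ge4$, the homeomorphism problem for compact $n$-manifolds, given by PL triangulations or by certificates, is RE-complete.*

In particular, the comparison algorithm cannot be improved to a decision procedure. Further consequences are in §8.

The algorithms for dimension $n$ contain finitely many positive rational constants, introduced in §3. Any sufficiently small values work. We prove that such values exist but do not calculate them, and we do not claim uniformity in $n$.

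### Method

The $\alpha$-approximation theorem says that a sufficiently well controlled homotopy equivalence is close to a homeomorphism. It does not say how much control is sufficient. We apply it at a single accuracy on the sphere, and obtain a linear estimate at all accuracies by rescaling and patching. This gives a finite test guaranteeing that a PL map is close to a homeomorphism. From the test we construct a dense sequence of computable homeomorphisms of the cube, and from these we assemble all manifolds and embeddings.

The idea of using the Edwards–Kirby theorem to glue nearby embeddings is taken from [CK]. Colouring a grid of cubes to get uniform constants is a familiar device; compare [TV].

## 2. Topological preliminaries

We use the maximum norm $|\cdot|$ on $\mathbb R^n$ and the supremum norm $\|\cdot\|$ for maps. Put $I=I^n=[-1,1]^n$. With the uniform metric, $\operatorname{Homeo}(I)$ is a topological group. Let $G_n$ be the subgroup fixing $\partial I$ pointwise.

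Open and closed $r$-neighbourhoods are written $N_r(A)$ and $\overline N_r(A)$. An *open embedding* is a continuous, injective, open map.

We use four published results.

**(T1) Deformation of embeddings** (Edwards–Kirby [EK, Theorem 5.1]). Let $X$ be a manifold with a metric, $U\subset X$ open, $D\subset U$ compact, and $\varepsilon>0$. There is $\eta>0$ such that every open embedding $U\to X$ moving points by at most $\eta$ agrees on $D$ with a homeomorphism of $X$ moving points by at most $\varepsilon$.

We also use the following standard results from the same paper [EK, Corollaries 1.1–1.3].

- *Local contractibility:* $\operatorname{Homeo}(X)$ is locally contractible for compact $X$.
- *Isotopy extension:* a homeomorphism of $X$ isotopic to the identity agrees on any given compact set with a compactly supported homeomorphism.
- *Fragmentation:* for compact $X$, a homeomorphism isotopic to the identity is a product of homeomorphisms each supported in a member of a given open cover.

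**(T2) Stable homeomorphism theorem.** Every orientation-preserving homeomorphism of $\mathbb R^k$ or $S^k$, $k\ge1$, is isotopic to the identity. This is classical for $k\le3$, due to Quinn [Q] for $k=4$, and due to Kirby [Ki] for $k\ge5$.

**(T3) $\alpha$-approximation for spheres.** Fix a metric on $S^k$, $k\ge2$. Call $f:S^k\to S^k$ a *$\kappa$-equivalence* if there are a map $g$, a homotopy $fg\simeq\mathrm{id}$ whose tracks have diameter at most $\kappa$, and a homotopy $gf\simeq\mathrm{id}$ whose tracks have $f$-images of diameter at most $\kappa$. For every $\varepsilon>0$ there is $\kappa>0$ such that every $\kappa$-equivalence is within $\varepsilon$ of a homeomorphism.

This is due to Chapman–Ferry [CF] for $k\ge5$ and Jakobsche [J] for $k=2,3$. For $k=4$ see Ferry–Weinberger [FW]; that case rests on the work of Freedman and Quinn.

**(T4) Uniqueness of open cones** (Kwun [Kw]). If $V$ and $V'$ are open cone neighbourhoods with vertex $x$ in a locally compact Hausdorff space, there is a homeomorphism $V\to V'$ that is the identity near $x$.

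We also need an elementary observation.

> $(\star)$ Let $e:W\to Y$ be an open embedding of manifolds, and let $B$ be open with compact closure in $W$. If a connected set $B'\subset Y$ meets $e(B)$ and misses $e(\overline B\setminus B)$, then $B'\subset e(B)$.

Indeed, $B'\cap e(B)=B'\cap e(\overline B)$ is nonempty, open and closed in $B'$.

**Lemma 2.1.** *Let $e_k,h:W\to Y$ be open embeddings, with $e_k\to h$ uniformly on compact sets. Then each compact $K\subset h(W)$ lies in $e_k(W)$ for large $k$, and $e_k^{-1}\to h^{-1}$ uniformly on $K$.*

*Proof.* For $x\in W$, take an arbitrarily small open neighbourhood $B$ with compact closure. Choose a connected open neighbourhood $B'$ of $h(x)$ whose closure is compact and misses $h(\overline B\setminus B)$. By $(\star)$, $B'\subset h(B)$, and $B'\subset e_k(B)$ for large $k$. On $B'$ the two inverses then differ by at most $\operatorname{diam}B$. Finitely many such sets $B'$ cover $K$. ∎

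**Lemma 2.2.** *Let $U\subset I$ be open, $u:U\to I$ an open embedding, and $x\in U$. Then $u$ agrees near $x$ with a homeomorphism of $I$.*

*Proof.* The map $u$ preserves interior points and boundary points. After composing with a homeomorphism of $I$, we may therefore assume $u(x)=x$.

If $x$ is interior, put $H=\operatorname{int}I$. Otherwise put $H=I\setminus\{p\}$, where $p\in\partial I\setminus\{x\}$. Then $H$ is homeomorphic to Euclidean space or a half-space, so it is an open cone with vertex $x$. Choose an open cone neighbourhood $V\subset U$ of $x$. By (T4) there are homeomorphisms $H\to V$ and $u(V)\to H$ that are the identity near $x$. Composing them with $u$ gives a homeomorphism $h$ of $H$ equal to $u$ near $x$.

In the boundary case, $h$ extends to the one-point compactification $I$ of $H$. In the interior case, we may assume $h$ preserves orientation by composing with a reflection. By (T2) and isotopy extension, $h$ then agrees near $x$ with a compactly supported homeomorphism of $\operatorname{int}I$, which extends to $I$. ∎

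## 3. Linear estimates

Let $E$ be $\mathbb R^n$ or $[-m,m]^n$, with $m$ a positive integer. Neighbourhoods are taken in $E$. A *tile* is a unit cube in $E$ with integer vertices.

Given a continuous $f:E\to E$, a *$t$-section* is an open embedding $s$ of an open subset of $E$ into $E$ such that $|fs(x)-x|\le t$ for all $x$ in its domain.

**Lemma 3.1 (patching).** *There is a rational $\delta\in(0,1/4)$, depending only on $n$, with the following property. Let $f:E\to E$ be continuous and let $A$ be a union of tiles. Suppose that*

1. *for each tile $Q$ there is a $\delta$-section $s_Q$ defined on $N_1(Q)$ whose image contains $f^{-1}(N_{1/2}(Q))$;*
2. *$s$ is a $\delta$-section defined on $N_{1/4}(A)$.*

*Then some homeomorphism $e:E\to E$ is a $1$-section and equals $s$ on $A$.*

*Proof.* Colour each tile by the parities of the coordinates of its least vertex. There are $p=2^n$ colours, numbered $1,\dots,p$. Distinct tiles of one colour are at distance at least 1. Let $A_j$ be the union of $A$ and all tiles of colour at most $j$. Put $r_j=4^{-j-1}$.

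*The constants.* For a tile $Q$ and a union of tiles $B$, consider the sets
$$D=\overline N_{r_j/2}(B)\cap\overline N_{r_j/2}(Q)\ \subset\ U=N_{r_j}(B)\cap N_{r_j}(Q)\ \subset\ N_1(Q).$$
For fixed $j$, this triple depends up to translation only on which tiles meeting $Q$ belong to $E$ and which belong to $B$. So only finitely many triples occur as $E,B,Q$ vary.

Put $\delta_p=r_p/4$. Working downwards, choose rationals $0<\delta_j\le\delta_{j+1}/2$ such that (T1) holds for all these triples with $\varepsilon=\delta_{j+1}/2$ and $\eta=2\delta_j$. Put $\delta=\delta_0$.

*The induction.* We construct $\delta_j$-sections $e_j$ on $N_{r_j}(A_j)$ that equal $s$ on $A$. Start with $e_0=s$.

Given $e_j$, let $Q$ have colour $j+1$, and form $D$ and $U$ with $B=A_j$. For $x\in U$ we have $fe_j(x)\in N_{1/2}(Q)$. Hence $u=s_Q^{-1}e_j:U\to N_1(Q)$ is a well-defined open embedding, and
$$|u(x)-x|\le|u(x)-fs_Qu(x)|+|fe_j(x)-x|\le2\delta_j.$$
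So $u$ agrees on $D$ with a homeomorphism $\theta_Q$ of $N_1(Q)$ moving points by at most $\delta_{j+1}/2$. Then $s_Q\theta_Q$ is a $\delta_{j+1}$-section equal to $e_j$ on $D$. Define
$$e_{j+1}=\begin{cases}e_j&\text{on }N_{r_{j+1}}(A_j),\\ s_Q\theta_Q&\text{on }N_{r_{j+1}}(Q),\text{ for each }Q\text{ of colour }j+1.\end{cases}$$
The overlaps lie in the sets $D$. Thus $e_{j+1}$ is well defined, continuous and open.

To prove injectivity, suppose $e_{j+1}(x)=e_{j+1}(y)$. Applying $f$ gives $|x-y|\le2\delta_{j+1}<r_{j+1}$. If both points lie in $N_{r_{j+1}}(A_j)$, then $x=y$. Otherwise, say $x\in N_{r_{j+1}}(Q)$ with $Q$ of colour $j+1$. Then $y\in N_{r_j/2}(Q)$, so $y$ is not within $r_{j+1}$ of another tile of that colour. Hence $y\in N_{r_{j+1}}(Q)$ or $y\in D$. In both cases $e_{j+1}$ equals the injective map $s_Q\theta_Q$ at $x$ and $y$, so $x=y$.

*Conclusion.* The map $e=e_p$ is a 1-section defined on all of $E$. It is proper, since $e^{-1}(K)\subset\overline N_1(f(K))$. Its image is therefore open and closed, so it is onto. ∎

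**Lemma 3.2 (linear extension).** *Let $C\subset I$ be compact and $m\ge1$ an integer. Let $u$ be an open embedding into $I$, defined on a neighbourhood of $\overline N_{2/m}(C)$ and moving the points of that set by at most $\delta/m$. Then there is $\theta\in\operatorname{Homeo}(I)$ with $\theta=u$ on $C$ and $\|\theta-\mathrm{id}\|\le1/m$.*

*Proof.* Rescale by $m$. Apply Lemma 3.1 with $E=[-m,m]^n$ and $f=\mathrm{id}$. Take each $s_Q$ to be the inclusion, $A$ the union of the tiles meeting $C$, and $s$ the restriction of $u$. ∎

**Lemma 3.3 (linear approximation).** *For $n\ge2$ there is a rational $\kappa>0$ with the following property. Let $m\ge2$ be an integer and $t>0$. Let $f,g:\mathbb R^n\to\mathbb R^n$ be continuous maps, equal to the identity outside $(1-1/m)I$, such that*
$$\|fg-\mathrm{id}\|\le\frac\kappa m,\qquad \|gf-\mathrm{id}\|\le t,\qquad |x-y|\le t\ \Rightarrow\ |f(x)-f(y)|\le\frac\kappa m.\tag{$*$}$$
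*Then some $h\in G_n$ is within $1/m$ of $f$ on $I$.*

*Proof.* Let $\sigma$ be a multiple of the chordal metric on $S^n=\mathbb R^n\cup\{\infty\}$ with $\sigma(x,y)\le|x-y|$ on $\mathbb R^n$. Choose $\varepsilon>0$ such that
$$y\in[-1,2]^n,\quad \sigma(y,y')\le\varepsilon\quad\Longrightarrow\quad y'\ne\infty,\quad |y-y'|\le\delta.$$
Let $\kappa$ be a rational constant given by (T3) for this $\varepsilon$.

Rescale by $m$, so that $(*)$ holds with $\kappa$ in place of $\kappa/m$ and a new $t$. Extend $f$ and $g$ to fix $\infty$. The straight-line homotopies $fg\simeq\mathrm{id}$ and $gf\simeq\mathrm{id}$ are stationary near $\infty$. By $(*)$ they make $f$ a $\kappa$-equivalence. This remains true after any translation of coordinates.

Given a tile $Q$, translate coordinates so that $Q=[0,1]^n$. By (T3) there is a homeomorphism $h_Q$ of $S^n$ within $\varepsilon$ of $f$. Put $s_Q=h_Q^{-1}|N_1(Q)$.

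For $y\in N_1(Q)$ we have $\sigma(fs_Q(y),y)\le\varepsilon$. Thus $s_Q(y)\ne\infty$, and $s_Q$ is a $\delta$-section. If $f(x)\in N_{1/2}(Q)$, then $|h_Q(x)-f(x)|\le\delta$, so $x$ lies in the image of $s_Q$. This verifies the first hypothesis of Lemma 3.1 with $E=\mathbb R^n$.

Take $A=\{|x|\ge m\}$ and let $s$ be the inclusion of $N_{1/4}(A)$, on which $f$ is the identity. Lemma 3.1 gives a homeomorphism $e$ fixing $A$ pointwise, with $\|f-e^{-1}\|=\|fe-\mathrm{id}\|\le1$. Restrict $e^{-1}$ to $[-m,m]^n$ and scale back. ∎

## 4. Computable manifolds

We use the standard language of computable analysis [W, DM]. All constructions below are uniform: a program for the output is computed from programs for the inputs.

A *box* is a set $I\cap\prod(a_i,b_i)$ with rational $a_i,b_i$. A subset of $I$ is *effectively open* if it is the union of an r.e. family of boxes. The same definition applies to $I\times I$.

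**Definition.** A *computable $n$-manifold* is an $n$-manifold $X$ with finitely many open embeddings $\varphi_i:U_i\to X$, where the $U_i\subset I$ are open and the images cover $X$, together with programs witnessing the following.

- **(C1)** The sets $U_i$ and $\varphi_i^{-1}\varphi_j(B\cap U_j)$ are effectively open, uniformly in the box $B$.
- **(C2)** The sets $\{(x,y)\in U_i\times U_j:\varphi_i(x)\ne\varphi_j(y)\}$ are effectively open.

A *basic set* is a finite union of sets $\varphi_i(B)$, where $B$ is a box with $\overline B\subset U_i$. For a *compact computable manifold*, the data also include an expression of $X$ itself as a basic set.

Condition (C1) says that the transition maps have effectively open domains and can be evaluated to any precision. Condition (C2) is the effective Hausdorff property. The cube $I$ is a computable manifold with one chart.

Basic sets are open, have compact closure, and can be enumerated. A compact subset of an open set $W$ always lies in a basic set with closure in $W$.

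For an arbitrary finite atlas of a compact manifold, *oracle access* means access to enumerations as in (C1) and (C2), not necessarily computable, together with an expression of the manifold as a basic set.

A subset of $X$ is effectively open if it is so in each chart. A partial map is *computable* if preimages of effectively open sets are uniformly effectively open. In particular, its domain is effectively open. For a map $I\to\mathbb R^n$, computability is equivalent to being able to compute rational PL approximations to any given accuracy.

Computable maps are closed under composition, restriction to effectively open sets, and finite unions of maps that agree on overlaps. We need two further facts.

**(F1)** Call a compact set *effective* if it is obtained from closures of basic sets by taking products, removing effectively open sets, and taking images under computable maps defined on them. For effective $K,K'$ and effectively open $W$, the conditions $K\subset W$ and $K\cap K'=\emptyset$ are semidecidable. The complement of $K$ is effectively open. It is also semidecidable whether a strict inequality between computable real functions holds throughout $K$.

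These are the usual consequences of searching for finite subcovers. The assertions about disjointness and complements use (C2).

**(F2)** The inverse of a computable open embedding is computable. In particular, its image is effectively open.

To prove (F2), work in charts with $u:U\to I$. By $(\star)$, $u(U)$ is the union of those boxes $B'$ for which there are a box $B$ and a rational point $q\in B$ with
$$\overline B\subset U,\qquad u(q)\in B',\qquad u(\overline B\setminus B)\cap\overline{B'}=\emptyset.$$
These conditions are semidecidable by (F1), so $u(U)$ is effectively open. Applying this to restrictions of $u$ proves (F2).

## 5. Computable homeomorphisms of the cube

**Proposition 5.1.** *An algorithm enumerates programs for a dense subgroup $\Gamma\subset\operatorname{Homeo}(I)$.*

*Proof.* We first enumerate a dense set of computable elements of $G_n$. For $n=1$, use the rational PL homeomorphisms. In Steps 1 and 2, assume $n\ge2$.

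*Step 1: certified pairs.* Call $(f,m)$ *certified* if there are $g$ and a rational $t$ such that the hypotheses of Lemma 3.3 hold and $f,g$ are PL with rational data. Given $f,g,m,t$, these hypotheses are statements in the linear arithmetic of the reals, so they are decidable. Hence the certified pairs are r.e. They have two properties.

**(a)** If $(f,m)$ is certified, some $h\in G_n$ satisfies $\|h-f\|\le1/m$.

**(b)** For every $h\in G_n$ and $\varepsilon>0$, there is a certified $(f,m)$ with $\|f-h\|<\varepsilon$ and $1/m<\varepsilon$.

Property (a) is Lemma 3.3. For (b), extend $h$ by the identity. The maps $x\mapsto sh(x/s)$ converge uniformly to $h$ as $s\uparrow1$, so we may assume $h$ is the identity outside $sI$ for some $s<1$.

Choose $m$ with $1/m<\min(\varepsilon,1-s)$. Choose a rational $t>0$ such that $|x-y|\le t$ implies $|h(x)-h(y)|\le\kappa/(2m)$. Take rational PL approximations $f$ of $h$ and $g$ of $h^{-1}$, equal to the identity outside $(1-1/m)I$. If they are close enough, they satisfy $(*)$, by uniform continuity of $h$ and $h^{-1}$.

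*Step 2: passing to a limit.* Start with any certified $(f_0,m_0)$. Given $(f_j,m_j)$, search for a certified $(f_{j+1},m_{j+1})$ satisfying
$$m_{j+1}\ge2m_j,\qquad \|f_{j+1}-f_j\|+\frac2{m_{j+1}}\le\frac2{m_j},$$
$$|f_{j+1}(x)-f_{j+1}(y)|>\frac4{m_{j+1}}\quad\text{for all }x,y\in I\text{ with }|x-y|\ge2^{-j}.$$
These conditions are decidable. The search terminates: take $h$ from (a) for $(f_j,m_j)$, and apply (b) to $h$ with $\varepsilon$ small.

The $f_j$ converge on $I$ to a map $F$ with $\|F-f_j\|\le2/m_j$ for all $j$. So $F$ is computable, and the last displayed condition makes it injective. By (a), $F$ is a uniform limit of elements of $G_n$, so it maps $I$ onto $I$ and fixes $\partial I$. Hence $F\in G_n$.

By (b), the maps $F$ obtained from all starting pairs are dense in $G_n$.

*Step 3: the boundary.* For $g\in\operatorname{Homeo}(\partial I)$, define its cone by $\widehat g(x)=|x|\,g(x/|x|)$ and $\widehat g(0)=0$. Coning is a continuous homomorphism.

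Suppose $n\ge2$. Project the $2n$ cubes $\{x_i=\pm1,\ |x|\le2\}$ radially to $\partial I$. This gives explicitly parametrized $(n-1)$-cells whose interiors cover $\partial I$. Transplant the dense sequence in $G_{n-1}$ to each cell, extend by the identity, and take cones. The resulting homeomorphisms of $I$ are computable.

Let $\Gamma$ be generated by these cones (none if $n=1$), the dense sequence in $G_n$, and a coordinate reflection. By (F2), we can enumerate programs for all words in the generators and their inverses.

The closure of $\Gamma$ is a subgroup containing $G_n$. By (T2) and fragmentation on $\partial I$, it also contains every cone; for $n=1$ this is immediate. Every $h\in\operatorname{Homeo}(I)$ is the product of the cone on $h|\partial I$ and an element of $G_n$. So $\Gamma$ is dense. ∎

The next lemma turns approximate agreement into exact agreement.

**Lemma 5.2 (effective extension).** *Let $C\subset I$ be a finite union of closures of boxes, and let $m\ge1$ be an integer. Let $u$ be a computable open embedding into $I$, defined on a neighbourhood of $\overline N_{4/m}(C)$ and moving the points of that set by less than $\delta/m$. From these data one can compute $\theta\in\operatorname{Homeo}(I)$ with $\theta=u$ on $C$ and $\|\theta-\mathrm{id}\|\le4/m$.*

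*Proof.* Starting with $\theta_0=\mathrm{id}$ and $m_0=m$, we find $\theta_j\in\Gamma$ and integers $m_j$ such that:

- $(a_j)$ The map $\theta_j^{-1}u$ moves the points of $\overline N_{4/m_j}(C)$ by less than $\delta/m_j$.
- $(b_j)$ If $|x-y|\le2/m_j$, then $|\theta_j(x)-\theta_j(y)|<2^{2-j}$.
- $(c_j)$ We have $m_{j+1}\ge2m_j$ and $\|\theta_j^{-1}\theta_{j+1}-\mathrm{id}\|<2/m_j$.

Conditions $(a_0)$ and $(b_0)$ hold. Given $\theta_j$ and $m_j$, search for a pair $(\theta_{j+1},m_{j+1})$ satisfying $(a_{j+1})$, $(b_{j+1})$ and $(c_j)$. These conditions are semidecidable by (F1), so it suffices to show that such a pair exists.

Apply Lemma 3.2 to $\theta_j^{-1}u$ and the compact set $\overline N_{2/m_j}(C)$. It gives $\theta'$ with $\|\theta'-\mathrm{id}\|\le1/m_j$ such that $h=\theta_j\theta'$ equals $u$ on that set. For large $m_{j+1}$, all three conditions hold with $h$ in place of $\theta_{j+1}$. With $m_{j+1}$ fixed, they define an open subset of $\operatorname{Homeo}(I)$. This subset is nonempty, so it meets $\Gamma$.

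By $(b_j)$ and $(c_j)$,
$$\|\theta_{j+1}-\theta_j\|\le2^{2-j},\qquad \|\theta_{j+1}^{-1}-\theta_j^{-1}\|<2/m_j\le2^{1-j}/m.$$
Thus $\theta_j$ and $\theta_j^{-1}$ converge at known rates to mutually inverse computable maps $\theta$ and $\theta^{-1}$. Summing the second estimate gives $\|\theta-\mathrm{id}\|=\|\theta^{-1}-\mathrm{id}\|\le4/m$. Passing to the limit in $(a_j)$ gives $\theta=u$ on $C$. ∎

## 6. Enumerating embeddings

**Theorem 6.1.** *Given computable $n$-manifolds $X$ and $Y$, an algorithm enumerates a family $\mathcal E(X,Y)$ of computable open embeddings of open subsets of $X$ into $Y$, with the following property. For every open $U\subset X$, every open embedding $h:U\to Y$, and every compact $K\subset U$, some sequence in $\mathcal E(X,Y)$ is defined on $K$ and converges to $h$ uniformly on $K$.*

*Proof.* *The family.* Start with the empty map and all maps $\psi\gamma\varphi^{-1}$ on their natural domains, where $\varphi$ and $\psi$ are charts of $X$ and $Y$ and $\gamma\in\Gamma$. Close this family under the following operation, which we call *splicing*.

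The input consists of two members $e,e'$, basic sets $P,V\subset X$, a chart of $X$, a finite union $O$ of boxes with closure in that chart, and an integer $m\ge1$. Identify the image of the chart with its domain $U_0\subset I$, and restrict $e'$ to $U_0$.

1. Verify that $u=(e')^{-1}e$, regarded as a partial map from $U_0$ to $U_0$, satisfies the hypotheses of Lemma 5.2 for $C=\overline O$ and $m$. Compute the resulting $\theta$, and put $e''=e'\theta$ on its natural domain in $U_0$. This is a computable open embedding equal to $e$ on $\overline O$.
2. Verify that $\overline P\subset\operatorname{dom}e$, that $\overline V\subset\operatorname{dom}e''$, and that
$$(\overline P\setminus O)\cap(\overline V\setminus O)=\emptyset,\qquad e(\overline P\setminus O)\cap e''(\overline V\setminus O)=\emptyset.$$
3. Output the map on $P\cup V$ that equals $e$ on $P$ and $e''$ on $V$.

Since $P\cap V\subset O$, the output is well defined, computable and open. To see that it is injective, suppose $e(x)=e''(y)$ with $x\in P$ and $y\in V$. By step 2, one of $x,y$ lies in $O$. If $x\in O$, then $e''(x)=e''(y)$. If $y\in O$, then $e(x)=e(y)$. Either way $x=y$.

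All verifications are semidecidable by (F1) and (F2). Running all possible splicings in parallel therefore enumerates the family $\mathcal E(X,Y)$.

*Density.* Fix $h:U\to Y$. Call a compact subset of $U$ *good* if, on some open neighbourhood of it, $h$ is a uniform limit of members of $\mathcal E(X,Y)$.

By Lemma 2.2 and Proposition 5.1, each point of $U$ has a good compact neighbourhood lying in a chart. By compactness of $K$, it suffices to prove that $A\cup B$ is good whenever $A$ and $B$ are good and $B$ lies in a chart $U_0$.

Let $e_k\to h$ uniformly on an open set $W_A\supset A$. Let $e_k'\to h$ uniformly on an open set $W_B$ with $B\subset W_B\subset U_0$. Choose basic sets $P\supset A$ and $V\supset B$ with $\overline P\subset W_A$ and $\overline V\subset W_B$. Choose a finite union $O$ of boxes with
$$\overline P\cap\overline V\subset O,\qquad \overline O\subset W_A\cap W_B.$$

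Fix a compact neighbourhood of $\overline O$ in $W_A\cap W_B$. By Lemma 2.1, the maps $(e_k')^{-1}e_k$ are eventually defined on it and converge uniformly to the identity there. So for each sufficiently large $m$, step 1 succeeds for all large $k$.

Choose $m=m_k\to\infty$ slowly enough that step 1 succeeds for all large $k$. The resulting $\theta_k$ converge to the identity. Hence $e_k''=e_k'\theta_k$ is eventually defined on $\overline V$ and converges uniformly to $h$ there.

The compact sets $\overline P\setminus O$ and $\overline V\setminus O$ are disjoint, and so are their images under $h$. Thus step 2 also succeeds for large $k$. The spliced maps converge uniformly to $h$ on $P\cup V$, so $A\cup B$ is good. ∎

**Proof of Theorem B.** Enumerate those $e\in\mathcal E(X,Y)$ for which $X\subset\operatorname{dom}e$ and $Y\subset\operatorname{im}e$. These conditions are semidecidable by (F1) and (F2), and they say that $e$ is a homeomorphism.

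By Theorem 6.1, any homeomorphism $X\to Y$ is a uniform limit of members of $\mathcal E(X,Y)$ defined on all of $X$. By Lemma 2.1, these members are eventually onto. ∎

These algorithms use $X$ and $Y$ only through the data in (C1) and (C2) and the given basic covers. They therefore work equally well with oracle access to arbitrary finite atlases, producing maps computable relative to the oracle.

## 7. Certificates

### Attaching a chart

Let $X$ be a computable $n$-manifold and let $e\in\mathcal E(I,X)$. Let $P\subset X$ and $V,O\subset I$ be basic sets. Suppose the following semidecidable conditions hold:
$$\overline O\subset\operatorname{dom}e,\qquad e\big((\overline O\setminus O)\cap\overline V\big)\cap\overline P=\emptyset.\tag{$**$}$$
Form $X'$ from $P\sqcup V$ by identifying $v$ with $e(v)$ for all $v\in V\cap O\cap e^{-1}(P)$.

This glues two manifolds along a homeomorphism of open subsets. By $(**)$, the set of identified pairs is the intersection of $V\times P$ with the effective compact set
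$$\{(v,e(v)):v\in\overline O\}\subset I\times X.$$
The unidentified pairs in $V\times P$ therefore form an effectively open set. So $X'$ is Hausdorff and satisfies (C2), using as charts the set $V$ and the restrictions to $P$ of the charts of $X$. Condition (C1) follows from (F2). Thus $X'$ is a computable manifold.

Let $\mathcal M$ be the r.e. family of computable manifolds obtained from the empty manifold by finitely many such attachments.

**Proposition 7.1.** *Every compact subset of a topological $n$-manifold $M$ has an open neighbourhood homeomorphic to a member of $\mathcal M$.*

*Proof.* The compact set is a finite union of compact sets, each lying in the image of an open embedding $\psi:U\to M$ with $U\subset I$ open. We induct on their number.

Suppose $A$ is compact and lies in an open set $X\subset M$ that has been identified with a member of $\mathcal M$. Let $B\subset\psi(U)$ be compact. We find the required neighbourhood of $A\cup B$.

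Choose a basic set $P\subset X$ containing $A$. Choose a basic set $V\subset I$ containing $\psi^{-1}(B)$, with $\overline V\subset U$. Put $W=\psi^{-1}(X)$. The set $\overline V\cap\psi^{-1}(\overline P)$ is a compact subset of $W$, so it lies in a basic set $O$ with $\overline O\subset W$. Then
$$\psi(\overline V\setminus O)\cap\overline P=\emptyset.$$

By Theorem 6.1 there are $e_k\in\mathcal E(I,X)$ converging uniformly to $\psi$ on a compact neighbourhood of $\overline O$ in $W$. The maps $\psi^{-1}e_k$ are eventually defined there and converge to the identity. By (T1), for large $k$ they agree on $\overline O$ with homeomorphisms $\theta_k$ of $U$ that converge uniformly to the identity.

Put $\psi_k=\psi\theta_k$. For large $k$,
$$\psi_k=e_k\text{ on }\overline O,\qquad \psi_k(\overline V\setminus O)\cap\overline P=\emptyset,\qquad B\subset\psi_k(V).$$
The first two properties give $(**)$ for $e_k$. They also show that a point $v\in V$ has $\psi_k(v)\in P$ exactly when $v\in O$ and $e_k(v)\in P$.

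The attachment defined by $(e_k,P,V,O)$ is therefore homeomorphic to $P\cup\psi_k(V)$. This is an open neighbourhood of $A\cup B$ in $M$. ∎

### The certificates

If $X\in\mathcal M$ and a basic set $P\subset X$ satisfies the semidecidable condition $\overline P\subset P$, then $P$ is a compact computable manifold. The construction of such a $P$ is described by a finite record of:

- the elements of $\Gamma$ used, each a word in generators named by the rational PL data of Proposition 5.1;
- the charts, boxes and integers used in each splicing and each attachment;
- the boxes making up $P$.

**Definition.** A *certificate* $c\in\mathcal C_n$ is such a record, together with an integer $T$ such that all the required verifications, performed in order, finish within $T$ steps. We put $M_c=P$.

**Proof of Theorem A.** Membership in $\mathcal C_n$ is decided by running the verifications for $T$ steps. Part 2 holds by construction.

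For part 1, apply Proposition 7.1 to the compact set $M$ itself. This gives $X\in\mathcal M$ homeomorphic to $M$. Being compact, $X$ is a basic subset of itself. Take $P=X$ and $T$ large enough.

For part 4, run the algorithm of Theorem B on $M_c$ and $M_{c'}$, and halt at its first output.

For part 3, run the oracle version of that algorithm on the pairs $(M,M_c)$, for all $c\in\mathcal C_n$ in parallel. By part 1, one of these computations produces an output. Return the corresponding $c$. Only finitely many queries have been made.

Finally, suppose $M$ is given by a PL triangulation. Each closed vertex star is stellar equivalent to an $n$-simplex, by the Alexander–Newman theorem [L]. Search for such equivalences. Stellar moves are realized by rational PL homeomorphisms, and a simplex is computably homeomorphic to $I$. The open vertex stars thus become charts. They satisfy (C1) and (C2), because points can be compared in barycentric coordinates.

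For each vertex $v$, consider the compact set where its barycentric coordinate is at least $1/(n+1)$. These sets cover $M$, and by (F1) we can find a basic set containing each of them. So $M$ is a compact computable manifold, and the preceding search applies. ∎

The particular format of the certificates does not matter. By Theorem B, any other r.e. list of compact computable $n$-manifolds containing all homeomorphism types can be algorithmically translated into $\mathcal C_n$, and conversely.

## 8. Consequences

**Proof of Corollary C.** The problem is r.e. by parts 3 and 4 of Theorem A. For triangulations, the search for stellar equivalences also verifies that the inputs are PL manifolds.

For $n\ge4$, Markov's construction reduces the RE-hard triviality problem for finitely presented groups to homeomorphism of closed triangulated $n$-manifolds [Ma; FHK, §§1–2]. Part 3 transfers this reduction to certificates. ∎

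Bastl et al. [B+, §1] ask whether smoothability of topological 4-manifolds is decidable, and which fundamental groups allow an algorithmic classification. The first two parts of the next corollary are partial answers.

**Corollary D.**

1. *The set of $c\in\mathcal C_4$ for which $M_c$ is smoothable is r.e.*
2. *For each $b$, there is an algorithm deciding homeomorphism of closed connected orientable topological 4-manifolds with $|\pi_1|\le b$ and $\chi\le b$, given by certificates or triangulations.*
3. *For every compact topological manifold $M$, the mapping class group $\pi_0\operatorname{Homeo}(M)$ has a presentation with generators $x_1,x_2,\dots$ and an r.e. set of relators.*

*Proof.* (1) A 4-manifold is smoothable exactly when it has a PL structure. Enumerate the compact triangulated PL 4-manifolds and compare them all with $M_c$ in parallel.

(2) Hambleton and Kreck [HK] proved that there are only finitely many homeomorphism types of closed oriented 4-manifolds with a given finite fundamental group and Euler characteristic. Here $2\le\chi\le b$, so the class contains finitely many types. Build one certificate for each type into the algorithm. Compare each input with all of them in parallel. Exactly one comparison halts, and it identifies the type.

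(3) Make $M$ computable. Let $x_1,x_2,\dots$ be the dense sequence in $\operatorname{Homeo}(M)$ given by Theorem B, and let $G$ be the group it generates. By local contractibility, the identity component $H_0$ of $\operatorname{Homeo}(M)$ is open. Hence
$$\pi_0\operatorname{Homeo}(M)=G/(G\cap H_0).$$

Choose an open neighbourhood $\mathcal N\subset H_0$ of the identity defined by finitely many conditions $h(\overline P_i)\subset W_i$, with $P_i,W_i$ basic. By (F1), the set $R$ of words in the $x_i^{\pm1}$ whose values lie in $\mathcal N$ is r.e. It includes all relations of $G$.

Let $L$ be the subgroup generated by $G\cap\mathcal N$. Its closure contains $\mathcal N$, so it is an open subgroup and contains $H_0$. Given $g\in G\cap H_0$, choose $l\in L$ with $l^{-1}g\in\mathcal N$. Then $l^{-1}g\in L$, so $g\in L$. Thus $L=G\cap H_0$, and $\langle x_1,x_2,\dots\mid R\rangle$ is the required presentation. ∎
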